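# Planar behaviours can be composed in almost logarithmic depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that reachability in undirected grid graphs has polynomial-size circuits of depth $\log n\,(\log\log n)^{O(1)}$, improving on $O(\log^2 n)$. The same bound holds for products in Temperley–Lieb monoids and for running planar deterministic two-way automata.

## 1 Introduction

The subject of this paper is the circuit depth needed to solve a maze. In *undirected grid graph reachability* (UGGR), we are given a subgraph of the $n\times n$ grid and asked whether two vertices $u,v$ are connected. The problem is in $\mathsf{L}$ (Blum and Kozen, 1978). Allender et al. (2009) single it out as a natural problem that is hard for $\mathsf{NC}^1$ but not known to be hard for $\mathsf{L}$, and its place between these classes has remained open. The best depth bound that we know of is $O(\log^2 n)$, which holds for all graphs (Borodin, 1977).

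**Example 1.1.** In the following maze, $u$ and $v$ are connected.

```
u---o   o---o
    |   |   |
o---o   o   o
|       |   |
o---o---o   v
```

All that matters about the two left columns is that they join $u$ to the bottom row. This *behaviour* can be drawn as a single arc.

Our starting point is the idea behind the work of Nguyễn, Noûs and Pradic (2023) on two-way automata: behaviours drawn without crossings are closed under composition. They use it to prove aperiodicity. We use it for compression, since a part of a maze can be replaced by a planar diagram whose size is linear in its perimeter.

Doing this on larger and larger squares does not suffice, because there are $\log n$ stages and each gluing is again a maze. We instead keep redrawing the parts, at all scales simultaneously.

**Theorem 1.2.** *UGGR is decided by logspace-uniform Boolean circuits of fan-in two, polynomial size and depth $\log n\,(\log\log n)^{O(1)}$.*

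Depth $\Omega(\log n)$ is necessary, so this determines the depth of UGGR up to a power of $\log\log n$. It falls short of membership in $\mathsf{NC}^1$.

**Corollary 1.3.** *The same bounds, in terms of the input size $n$, hold for the following problems:*

- *multiplying a list of elements of a Temperley–Lieb (Jones) monoid whose degree is part of the input;*
- *deciding whether a given planar deterministic two-way automaton accepts a given word, when the order on states is supplied and the end-marker transitions are also planar.*

*Moreover, if UGGR is $\mathsf{L}$-hard under $\mathsf{NC}^1$ many-one reductions, then every language in $\mathsf{L}$ has such circuits.*

**Plan of the paper.** Section 2 turns mazes into systems of curves and introduces *charts*, which describe the part of a region lying outside its subregions. The proof then has two halves. Section 3 shows that $t$ rounds of local rewriting of a tree can be simulated in depth almost linear in $t$. Section 4 solves mazes by $O(\log n/\log\log n)$ such rounds.

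### 1.1 Related work

**Planar behaviours and mazes.** Hines (2006) proposed viewing Temperley–Lieb diagrams as two-way automata. Nguyễn, Noûs and Pradic (2023) determined the expressive power of a fixed planar automaton. Earlier, Barrington et al. (1998) placed mazes of constant width in $\mathsf{AC}^0$. Here the width is unbounded. Allender et al. (2009) prove UGGR equivalent to several other problems, including evaluating a finished game of Hex, so Theorem 1.2 covers these too.

It matters that the input comes with a drawing: for graphs given by adjacency lists, connectivity is $\mathsf{L}$-complete already on forests (Cook and McKenzie, 1987).

**Parallel algorithms on planar graphs.** The closest algorithms are those of Holm and Tětek (2023) and Chang and Zheng (2024). They cut a drawn planar graph along separators and replace the pieces by smaller ones. The latter computes connected components in $O(1)$ rounds on machines with memory $n^\delta$. Computation inside a machine is free in that model, so these results do not by themselves give depth $o(\log^2 n)$.

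Our cuts come from Miller (1986). Repeating them while controlling perimeters and holes follows Frederickson (1987) and Klein, Mozes and Sommer (2013). Recording parallel strands by their number is standard in computational topology (see Agol, Hass and Thurston, 2006). Updating all levels of a tree at once is in the spirit of Cole's (1988) merge sort. Our contribution is a local rule that keeps a hierarchy of regions balanced while its height decreases.

## 2 Preliminaries

**Notations.** We assume that $n$ is large and put $\Lambda=\lceil\log_2 n\rceil$. A computation is *cheap* if it has uniform circuits of size $\Lambda^{O(1)}$ and depth $(\log\Lambda)^{O(1)}$. Thus any $\mathsf{NC}$ computation on $\Lambda^{O(1)}$ bits is cheap. Pictures are drawn on the sphere.

**Definition 2.1.** A *tiled curve system* is an $n\times n$ array of square tiles, together with a finite union $\Gamma$ of disjoint simple closed curves inside the array. The curves avoid corners and cross each side of a tile at most twice. They meet each tile in at most four components, called *fragments*, so a tile is described by $O(1)$ bits. The problem SAMECURVE asks whether two given distinct fragments belong to the same curve.

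**Lemma 2.2.** *UGGR reduces to polynomially many parallel instances of SAMECURVE, with additional depth $O(\log n)$.*

*Proof.* Centre a tile at each vertex, and let $\Gamma$ bound a thin neighbourhood of the graph. Then $u$ and $v$ are connected exactly when no curve of $\Gamma$ separates them.

Fix a path from $u$ to $v$ in the full grid, with at most one turn. It crosses $\Gamma$ twice along each missing edge and nowhere else. A curve separates $u$ from $v$ exactly when it contains an odd number of these crossing points. The answers for all pairs of fragments tell us which points lie on the same curve, and the parities take depth $O(\log n)$. ∎

Fix an instance of SAMECURVE. Remove from the array a small disc around a point of each of the two fragments, and call the resulting surface $S$. Now $\Gamma$ consists of closed curves and two arcs. We must decide whether these arcs join one puncture to the other. Closed curves are irrelevant and may be deleted at any time.

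**Definition 2.3.** A *region* is a compact connected surface $X\subseteq S$ whose boundary circles are transverse to $\Gamma$. Its *holes* are the components of its complement in the sphere. Its *perimeter* $|X|$ is the number of points of $\Gamma\cap\partial X$.

**Definition 2.4.** Let some disjoint regions, called *children*, lie in the interior of $X$. The *remainder* is $X$ minus their interiors.

A *cable of width* $w\ge1$ is a rectangle embedded in the remainder. It meets the boundary of the remainder exactly in two opposite sides, and it meets $\Gamma$ in $w$ parallel segments joining these sides.

A *chart* of $X$ is a family of disjoint cables covering all of $\Gamma$ in the remainder. We write $\operatorname{cab}(X)$ for their number.

A chart is encoded as follows. In each component of the remainder, cap every boundary circle with a disc and contract that disc to a vertex. The cables become the edges of a plane multigraph. We make it connected by adding a minimal set of *links*, which are edges disjoint from $\Gamma$ and are not counted as cables. We record:

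- these plane graphs, with the widths in binary;
- the child or hole to which each circle belongs;
- an origin on each circle, so that a region and its child number the points of $\Gamma$ on it in the same way.

This determines the remainder and its curves up to homeomorphism. Our manipulations of charts consist of drawing and deleting edges, computing faces, components and spanning forests, and adding and comparing integers. All of these are in $\mathsf{NC}$.

**Definition 2.5.** A *cut* of $X$ is a simple closed curve on the sphere that is transverse to $\Gamma$, avoids the children, and passes through each hole at most once. Removing a thin band along it divides $X$ into two regions, its *sides*.

Each side is connected, being a disc with some discs removed from its interior and some bites taken from its boundary. Its holes are the holes of $X$ lying entirely on that side, and one new hole.

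**Remark 2.6.** Suppose that $X$ has at most six holes and is a child of $P$. Replacing $X$ by the two sides of a cut adds at most 18 cables to the chart of $P$. Indeed, the cut meets $X$ in one closed curve or in at most six arcs. The band along each of them contributes at most one cable. Each end of an arc forces at most one existing cable to be divided lengthwise.

We use the following special case of the cycle separator theorem.

**Theorem 2.7** (Miller, 1986). *Consider a simple plane triangulation with $m$ vertices, carrying nonnegative weights of total 1. One can find in $\mathsf{NC}$ a simple cycle with $O(\sqrt m)$ vertices such that the vertices strictly on either side of it weigh at most $2/3$.*

## 3 Local rewriting of trees has shallow circuits

**Definition 3.1.** Let $\Delta=\Lambda^{O(1)}$. Consider rooted trees in which each node has a level, a label of at most $\Delta$ bits, and a list of at most $\Delta$ children at the level just below.

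A *local move* replaces each node $X$ by at most $\Delta$ nodes of the same level, its *heirs*. Every child of an heir of $X$ must be an heir of a child of $X$, so it is named by two indices in $[\Delta]$. The heirs of $X$, their labels and the names of their children must be cheaply computable from the labels of $X$ and its children. The circuit may depend on the level and on the number of the move.

Since pointers only ever lead one level down, $t$ moves at $X$ depend only on descendants of depth at most $t$. We call the table of their labels, indexed by words in $[\Delta]^{\le t}$, the *$t$-cone* of $X$.

**Lemma 3.2.** *The labels of the heirs of $X$ after $t$ local moves can be computed from its $t$-cone in size $\Delta^{O(t)}$ and depth $t\,(\log t+\log\Lambda)^{O(1)}$.*

*Proof.* Adding idle moves, assume that $t$ is a power of two. An heir of generation $t$ is named by a word in $[\Delta]^t$. Our circuit also outputs the names of its children, each consisting of a child of $X$ and such a word. The case $t=1$ holds by definition. For $t=2r$, we proceed as follows.

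1. Apply the circuit for the first $r$ moves, in parallel, to all descendants of $X$ of depth at most $r$. Their $r$-cones are subtables of the input. We obtain $\Delta^{O(t)}$ nodes with labels and child pointers.
2. For each heir $Y$ of $X$ of generation $r$, assemble its $r$-cone, all of whose nodes were obtained in step 1. To do this, tabulate the map sending a node and a word of child indices to the node reached, doubling the length of the words each time. This takes $O(\log t)$ lookups in tables of size $\Delta^{O(t)}$, each of depth $O(t\log\Delta)$.
3. Apply the circuit for the last $r$ moves to every such $Y$, in parallel. One more lookup translates the names of the children.

The depth $D$ and size $Z$ therefore satisfy
$$D(t)\le 2D(t/2)+O(t\log t\log\Delta),\qquad Z(t)\le\Delta^{O(t)}Z(t/2).$$
Hence $D(t)\le tD(1)+O(t\log^2t\log\Delta)$ and $Z(t)=\Delta^{O(t)}$. A gate is specified by $O(t\log\Delta)$ bits recording its position in the recursion, and its wires can be computed within that space. ∎

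## 4 Curves can be traced by local rewriting

This section supplies the moves to which Lemma 3.2 will be applied.

**Theorem 4.1.** *An instance of SAMECURVE can be turned, in polynomial size and depth $O(\log n)$, into a tree whose root label gives the answer after $O(\log n/\log\Lambda)$ local moves.*

We first give the overall argument, leaving two lemmas to the subsections.

The nodes of our trees are regions, and their children are as in Definition 2.4. Each node $X$ has an integer *budget* $1\le\omega(X)\le\Lambda^2$. Its label consists of its chart, its budget and the budgets of its children. Its *size* is
$$\sigma(X)=\operatorname{cab}(X)+\sum_{C\text{ child of }X}\omega(C).$$
For a level $h$ and a time $0\le s\le\Lambda$, put
$$\beta_h(s)=\Lambda^{12+66h-6s},\qquad B_s=\Lambda^{100}(1+s/\Lambda).$$
We maintain the following invariants for each node $X$ of level $h$ at time $s$.

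- **(I1)** $X$ has at most five holes.
- **(I2)** $|X|\le\beta_h(s)\,\omega(X)$.
- **(I3)** $\sigma(X)\le B_s\,\omega(X)$.
- **(I4)** If $h$ is the lowest remaining level, then $X$ has no children and its cables have width 1.

Only levels with $s\le 11h$ will be present, and there will be $O(\log n/\log\Lambda)$ levels. So all numbers have $O(\Lambda)$ bits, and labels have $\Lambda^{O(1)}$ bits.

The first operation, *splitting*, prepares a node for the next, smaller perimeter bound.

**Lemma 4.2.** *Suppose that the invariants hold at time $s$, and let $X$ have level $h$ with $s<11h$. From its label one can cheaply compute $N$ successive cuts, each applied to a region with at most six holes, together with charts and budgets for the resulting pieces $Y$, such that:*

*(a) each $Y$ has at most five holes and satisfies*
$$|Y|\le\beta_h(s+1)\,\omega(Y),\qquad \operatorname{cab}(Y)+\Lambda^8\sum_{C\subseteq Y}\omega(C)\le B_s\,\omega(Y),$$
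*where $C$ ranges over the children of $X$;*

*(b) $\displaystyle 18N+\sum_Y\omega(Y)\le\Big(1+\frac1{2\Lambda}\Big)\Lambda^8\,\omega(X)$;*

*(c) at the lowest level, all cables still have width 1.*

The second operation, *erasing*, composes behaviours.

**Lemma 4.3.** *Suppose that the invariants hold at time $11h$, and that $h$ is the lowest level. A local move removes this level and preserves the invariants.*

*Proof of Theorem 4.1.* Let $L=\lceil\log n/(40\log\Lambda)\rceil$, and pad the array with empty tiles to side $\Lambda^{40L}$. Delete the closed curves contained in a single tile.

*The initial tree.* For $0\le h\le L$, the nodes of level $h$ are the aligned squares of side $\Lambda^{40h}$, minus the punctures. Above them we put a chain of copies of $S$, at levels $L+1,\dots,12L+1$. All regions are shrunk slightly, so that children are disjoint and interior to their parent. All budgets are 1.

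A square of level $h$ has at most three holes and perimeter at most $8\Lambda^{40h}+4$. For $h\geq1$, its chart has $O(\Lambda^{80})$ cables, each joining two adjacent subsquares or a subsquare to the boundary. Their widths are computed by counting. A tile gets one cable per arc. Each copy of $S$ in the chain has perimeter 4 and size at most 3. Thus the invariants hold, and the tree is computable in depth $O(\log n)$.

*The schedule.* Let $T=132L$, which is at most $\Lambda$ for large $n$. At each time $s=0,\dots,T$, do the following.

1. If $s=11h$ for an integer $h$, erase level $h$.
2. If $s<T$, simultaneously split all remaining nodes of level at most $L+s/12$. Then, in every chart, replace each child that was split by its pieces, as in Remark 2.6.

The heirs of a split node are its pieces, and an unsplit node is its own heir. The cuts of a node avoid its children, so they do not interfere with the cuts of the children. Both are cheaply computable from the labels of the node and its children. Hence step 2 is a local move.

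*The invariants are preserved.* Let $Y$ be a piece of a split node. Lemma 4.2 gives (I1), (I2) and (I4). All the old children $C\subseteq Y$ were split too. By Remark 2.6, part (b) for these children and part (a) for $Y$, the new size of $Y$ is at most
$$\operatorname{cab}(Y)+\Big(1+\frac1{2\Lambda}\Big)\Lambda^8\sum_{C\subseteq Y}\omega(C)\le\Big(1+\frac1{2\Lambda}\Big)B_s\,\omega(Y)\le B_{s+1}\,\omega(Y).$$
The last inequality uses $B_s\le2\Lambda^{100}$ and $B_{s+1}=B_s+\Lambda^{99}$. This proves (I3).

Now consider the copy of $S$ at level $L+i$, which is not split before time $12i$. Until then it has three holes, perimeter 4 and budget 1. Its size stays at most 3 until time $12(i-1)$. By part (b), each of the next twelve steps multiplies its size by at most $2\Lambda^8$, and erasing its children can only reset the size to 2. Since $3(2\Lambda^8)^{12}\le\Lambda^{100}$, it satisfies (I3) throughout.

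*The answer.* The root, at level $12L+1$, is never split. At time $T=11\cdot12L$, level $12L$ is erased. The root then has no children, and its chart displays the two arcs of $\Gamma$. We have used $O(L)$ moves. ∎

*Proof of Theorem 1.2.* Apply Lemma 3.2 to the root, with $t=O(\log n/\log\Lambda)$. The size is $\Delta^{O(t)}=n^{O(1)}$ and the depth is $\log n\,(\log\Lambda)^{O(1)}$. Conclude by Lemma 2.2. ∎

*Proof of Corollary 1.3.* A Temperley–Lieb diagram is a graph without crossings on cyclically ordered vertices, and so is the transition profile of a planar automaton. Put the vertices of each such graph in strictly convex position, with polynomially bounded integer coordinates, and draw its edges straight. Place these drawings side by side, joining corresponding vertices by horizontal segments.

Disjoint segments are at inverse polynomial distance. Take a much finer, polynomial-size grid of closed pixels, keep the pixels that meet the drawing, and join those that share a side. This $\mathsf{NC}^1$ construction gives a maze with the same connectivity.

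The product of the diagrams is read off from the connections between the outermost vertices. For an automaton, the drawing represents the configuration graph, which has out-degree at most one. The configurations reached by leaving the right end-marker are sinks. In such a graph, a vertex reaches a sink exactly when they are connected in the undirected sense.

The last assertion follows by composing the reduction with Theorem 1.2. ∎

It remains to prove Lemmas 4.2 and 4.3. For the former, we begin with a single cut.

### 4.1 Cutting a region in two

**Lemma 4.4.** *Let $Y$ be a region with a chart. Suppose that:*

- *each child has at most five holes and perimeter at most $\mu$;*
- *each cable has width at most $\mu$;*
- *there are at most $K$ cables and boundary circles, counting those of the children.*

*Give the children, cables and holes of $Y$ nonnegative weights of total 1. Suppose that each weight is at most $1/6$, and strictly less for children. Then one can compute in $\mathsf{NC}$ a cut and charts of its sides such that:*

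*(i) the cut crosses $\Gamma$ at most $O(\mu\sqrt K)$ times;*

*(ii) the two charts consist of* old *cables, which are distinct cables of $Y$, possibly shortened, and of $O(\sqrt K)$* new *cables of width at most $\mu$;*

*(iii) on each side, the children, the old cables and the holes of $Y$ lying entirely on that side weigh less than $5/6$.*

*Proof.* The boundary circles of the children divide $Y$ into the children and the components of the remainder. Since every circle separates the sphere, these parts are the nodes of a tree whose edges are those circles. Give each component the weight of its cables and of the holes that it borders.

Choose a node $Z$ whose removal leaves subtrees of weight at most $1/2$. For each tree edge $b$ at $Z$, let $W(b)\le1/2$ be the weight of the subtree beyond $b$.

*Case 1: some $W(b)>1/6$.* This always happens if $Z$ is a child, since it then weighs less than $1/6$ and has at most five circles.

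Cut parallel to $b$, just outside the child bounded by $b$. The cut crosses $\Gamma$ at most $\mu$ times. The short segments between $b$ and the cut are parallel, so they form at most one new cable. All other cables are old. The sides weigh $W(b)$ and $1-W(b)$, both less than $5/6$.

*Case 2: $Z$ is a component of the remainder and every $W(b)\le1/6$.* Take the connected plane multigraph encoding $Z$. It has an edge, as otherwise the total weight would be at most $1/6$. Its second barycentric subdivision is a simple triangulation with $O(K)$ vertices.

Put the weight $W(b)$ on the vertex of each child circle $b$, the weight of each hole on its vertex, and the weight of each cable on its midpoint. Theorem 2.7 gives a simple cycle with $O(\sqrt K)$ vertices.

Expand the vertices and edges back into discs and cables. Where the cycle follows an edge, draw it alongside the cable. We obtain a simple closed curve that passes through each disc at most once. It crosses only the $O(\sqrt K)$ cables whose edges have an interior vertex on the cycle, and it crosses each of them $O(1)$ times. The resulting portions of these cables are declared new.

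Where the curve passes through the disc of a child circle $b$, replace the passage by a detour running close to $b$. We may go around either way, and thereby put everything beyond $b$ on either side. A detour crosses $\Gamma$ at most $\mu$ times. The segments between it and $b$ are parallel, so we merge them into one new cable, however many cables they came from. The cables crossed only by detours are merely shortened, and remain on the side of their midpoints. We now have a cut satisfying (i) and (ii).

Before the detours are chosen, each side weighs at most $2/3$. Send the child circles on the cycle to the first side, in order, until its weight is at least $1/2$ or none is left. Send the rest to the second side. The first side then weighs at most $2/3$. The second either receives nothing or weighs at most $1/2$. This proves (iii), and the choice is made by prefix sums. ∎

### 4.2 Splitting a node

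*Proof of Lemma 4.2.* Write $\omega=\omega(X)$ and $\beta'=\beta_h(s+1)\ge\Lambda^{12}$. Define the *load* of a piece $Y$ by
$$\ell(Y)=\frac{\operatorname{cab}(Y)+\Lambda^8\sum_{C\subseteq Y}\omega(C)}{B_s}+\frac{|Y|}{\beta'}.$$
We shall cut until all loads are at most $\Lambda^2-1$, and then set $\omega(Y)=\lfloor\ell(Y)\rfloor+1$. This gives a legal budget and both inequalities in (a).

*Preparation.* At the lowest level, let $\mu=1$. At any other level, let
$$\mu=\Lambda^2\beta_{h-1}(s)=\Lambda^{-58}\beta'.$$
By (I2), children have perimeter at most $\mu$. So a cable wider than $\mu$ has both ends on $\partial X$. Divide such cables lengthwise into cables of width at most $\mu$. By (I4), this is needed only above the lowest level, where it adds at most $|X|/\mu\le\Lambda^{64}\omega$ cables. By (I2) and (I3), we now have
$$\ell(X)\le\Lambda^8\omega+2\Lambda^6\omega.\tag{1}$$

*The cost of one cut.* Suppose that a piece $Y$ has at most six holes and load at most $2\Lambda^{10}$. Apply Lemma 4.4 to it, with any admissible weights. The new cables, the boundary points on them, and the new boundary points contribute a total load of at most
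$$E=O(\sqrt K)\left(\frac1{B_s}+\frac{\mu}{\beta'}\right).$$
We claim that $E\le1$.

- Above the lowest level, the definition of the load allows $K=O(B_s\Lambda^{10})=O(\Lambda^{110})$. Hence $E=O(\Lambda^{55-58})$.
- At the lowest level, every cable ends on $\partial Y$, so we may take $K\le6+|Y|=O(\Lambda^{10}\beta')$. Here $\beta'\le\Lambda^{72}\le B_s$, so $E=O(\Lambda^5/\sqrt{\beta'})=O(1/\Lambda)$.

Thus a cut increases the total load by at most 1. It also keeps all widths at most $\mu$, which gives (c).

*One round.* Do the following in parallel for each piece $Y$ of load greater than $\Lambda^2-1$.

First distribute its load among its children and cables. A child $C$ receives $\Lambda^8\omega(C)/B_s$. A cable receives $1/B_s$, plus $1/\beta'$ for each of its points of $\Gamma\cap\partial Y$. Holes receive nothing. Each share is at most 1, so Lemma 4.4 applies after normalization. Each side has load at most $\frac56\ell(Y)+1$ and at most six holes.

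If a side has six holes, cut it again, giving weight $1/6$ to each hole and zero to everything else. By (iii), each resulting piece keeps at most four of those holes, so it has at most five in all.

Altogether, at most three cuts replace $Y$ by pieces with at most five holes and load at most
$$\tfrac56\ell(Y)+2\le0.9\,\ell(Y).$$

*Counting the cuts.* As long as the total load is at most $2\Lambda^8\omega\le2\Lambda^{10}$, the estimates above apply. There are then $O(\log\Lambda)$ rounds, and each makes at most
$$3\cdot\frac{2\Lambda^8\omega}{\Lambda^2-1}\le7\Lambda^6\omega$$
cuts. So $N=O(\Lambda^6\log\Lambda)\,\omega$. By (1), the total load is at most $\Lambda^8\omega+2\Lambda^6\omega+N$. This is below $2\Lambda^8\omega$, so by induction on the cuts the assumption never fails.

There are $N+1$ pieces, and rounding adds at most 1 to each load. Therefore
$$18N+\sum_Y\omega(Y)\le\Lambda^8\omega+2\Lambda^6\omega+20N+1\le\Lambda^8\omega+\tfrac12\Lambda^7\omega,$$
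which is (b). The construction consists of $O(\log\Lambda)$ rounds of $\mathsf{NC}$ computations on $\Lambda^{O(1)}$ bits, so it is cheap. ∎

### 4.3 Erasing the lowest level

*Proof of Lemma 4.3.* Let $X$ have level $h+1$. At time $11h$, invariant (I2) gives $|X|\le\Lambda^{78}\omega(X)$, and each child has perimeter at most $\Lambda^{14}$. By (I3) there are $\Lambda^{O(1)}$ children, and by (I4) they have no children themselves. So the charts of $X$ and its children describe all of $\Gamma\cap X$, using $\Lambda^{O(1)}$ individual segments.

List these segments, glue the charts along their numbered circles, and compute the connected components of the curves. This is cheap. Delete the closed components. They lie in the interior of $X$, so no other remaining chart or perimeter changes.

What is left is the behaviour of $X$: a family of $|X|/2$ disjoint arcs, still drawn in $X$. Forget the children and make each arc a cable of width 1. Then (I4) holds, and
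$$\sigma(X)=|X|/2\le\Lambda^{78}\omega(X)\le B_s\,\omega(X).$$
The holes, perimeter and budget of $X$ are unchanged. Nodes of level $h$ have no heirs, and all other nodes are their own heirs. ∎

## 5 Some perspectives

Whether UGGR belongs to $\mathsf{NC}^1$ remains open. Improving our constants would not settle it, since the recursion of Lemma 3.2 already loses a factor of $\log t$ by reassembling cones at every scale.

The proof relies on behaviours having planar drawings of linear size. Directed reachability lacks this property; see the lower bound for planar emulators of Karczmarz and Włodarczyk (2026, Section 9). A similar depth bound for directed grids would therefore need another way of erasing a level.

Finally, our circuits use negation. Connectivity in general graphs requires monotone depth $\Omega(\log^2n)$ (Karchmer and Wigderson, 1990), and it would be interesting to know whether mazes do too.
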